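# Flux through the boundary and branch points of geodesic nets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Motivated by a question of Gromov, we bound the number of branch points of a geodesic net in terms of the forces acting on its boundary, in every dimension. A net in $\mathbb R^d$ with $n$ leaves has at most $n^{Cn}$ branch points, with $C$ universal, and a similar bound in terms of length holds on every closed Riemannian manifold. We also construct planar nets with exponentially many branch points. As an application, the possible densities of two-dimensional stationary integral varifolds in $\mathbb R^d$ form a discrete set.

## 1. Introduction

Strings of unit tension, knotted together and pulled at their ends, come to rest along geodesics. At each knot $v$ they satisfy
$$b(v):=\sum_{e\ni v}w_e\,\tau_{v,e}=0, \tag{1.1}$$
where $\tau_{v,e}$ is the unit tangent to the edge $e$ pointing away from $v$, and $w_e$ is the number of strings running along $e$.

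Accordingly, a **geodesic net** in a Riemannian manifold is a finite embedded graph, without loops or isolated vertices, whose edges are geodesic arcs with multiplicities $w_e\in\{1,2,\dots\}$. A vertex is **balanced** if (1.1) holds, and the net is **closed** if all its vertices are balanced. The **total imbalance** is $\sum_v|b(v)|$, and length is counted with multiplicity. A **leaf** is a vertex with a single edge, of multiplicity one. A **branch point** is a vertex with at least three edges.

By a theorem of Allard and Almgren [AA], every stationary integral $1$-varifold in a closed manifold is a closed geodesic net. Their theorem gives no bound on the number of branch points. The question whether this number is controlled by the number of leaves goes back to Gromov [G]. It is studied in $\mathbb R^d$ in [GM], and is stated in [NP] as a conjecture involving the number of unbalanced vertices and the total imbalance. We answer it in all dimensions, and determine the logarithm of the optimal bound up to a factor $\log n$.

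**Theorem.** *The following statements hold.*

**Nets in Euclidean space:** *There is a universal constant $C$ such that, for every $d$, a geodesic net in $\mathbb R^d$ with $k$ unbalanced vertices and total imbalance $I$ has at most*
$$\big[(k+2)(I+2)\big]^{C(I+2)}$$
*branch points. In particular, if its only unbalanced vertices are $n$ leaves, it has at most $n^{Cn}$ branch points, for a possibly larger universal $C$.*

**Closed nets:** *For every closed Riemannian manifold $(M,g)$ there is $C=C(M,g)$ such that a closed geodesic net of length $L$ has at most $(L+2)^{C(L+2)}$ branch points.*

**Discreteness of lengths:** *If $(M,g)$ is also real analytic, then the lengths of closed geodesic nets take only finitely many values in each bounded interval.*

**Exponential growth:** *For every $j\ge1$ there is a geodesic net in $\mathbb R^2$, with all multiplicities equal to one, whose only unbalanced vertices are $20j$ leaves, and which has at least $2^j-1$ branch points.*

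**Remark 1.1.** Memarian [M] proved sharp quadratic bounds for planar nets whose interior vertices all have degree three, or all have degree four. The closest result is due to Frolov [F], who answered the question in dimension two. He obtained the bound $(25n)^{2n^2}$ in the plane, and a bound of the form $\exp(CL^4\log L)$ on closed surfaces. (These bounds are quoted from memory and are not used below.) Our estimates improve both. To our knowledge, no bound was known in dimension three or higher, and no example with superpolynomial growth was known. We do not know whether $n^{Cn}$ can be replaced by $C^n$.

**Remark 1.2.** One step of our proof resembles the argument by which Maggi, Scardicchio and Stuvard [MSS] exclude multiple sheets in limits of almost-minimal surfaces. Every sheet pulls on the boundary with a unit conormal, the total pull is bounded by the data, and conormals confined to a wedge cannot cancel. A bound on a flux therefore determines an integer multiplicity.

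A similar mechanism acts in the interior of a net. The boundary flux bounds the number of strings pointing into any narrow wedge of directions. At a vertex whose edges lie in such a wedge, integrality forces this number to be conserved. This yields a second, quadratic, conservation law, which drives an induction on the number of strings.

**Remark 1.3.** Almost parallel strings behave like colliding particles, and some of our tools come from that setting. Lemma 2.2 is a discrete form of Serre's estimate on the total strength of collisions [S], which we prove with Maxwell's reciprocal figures. Induction on subsystems is classical in the counting of collisions; see [V], and [BFK] for uniform bounds. A hierarchy of speeds was used by Burago and Ivanov [BI] to produce exponentially many collisions of hard balls. Flux estimates for nets also appear in [GM].

Section 2 derives the consequences of the balance of forces. Section 3 treats nets made of almost parallel strings. Section 4 proves the upper bounds and the discreteness of lengths and densities. Section 5 contains the example with exponential growth. Unless stated otherwise, $C$ and $c$ denote positive universal constants, independent of the dimension.

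## 2. Strings under load

Written in coordinates, a geodesic net is a system of curved strings subject to external forces. We will also project and stretch such systems, so we work in the following generality.

A **loaded graph** in $\mathbb R^m$ is a finite graph with weights $w_e>0$ and $C^2$ maps $\gamma_e:[0,\ell_e]\to\mathbb R^m$ which agree at common vertices. The maps need not be injective or have unit speed. The force $f_{v,e}$ exerted by $e$ is $w_e\gamma_e'(0)$ at its initial vertex and $-w_e\gamma_e'(\ell_e)$ at its final vertex. The **load** is
$$\mathcal B:=\sum_v\Big|\sum_{e\ni v}f_{v,e}\Big|+\sum_e w_e\int_0^{\ell_e}|\gamma_e''|.$$
For a Euclidean geodesic net parametrized by arclength, the load is the total imbalance.

**Lemma 2.1 (Flux).** *For every unit vector $a$ and almost every $s\in\mathbb R$,*
$$\sum_e\ \sum_{r:\ a\cdot\gamma_e(r)=s}w_e\,|a\cdot\gamma_e'(r)|\le\mathcal B. \tag{2.1}$$
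*Moreover, $\sum_{e\ni v}|f_{v,e}|\le 2m\mathcal B$ at every vertex.*

*Proof.* Let $s$ be a regular value of all the functions $a\cdot\gamma_e$, not attained at a vertex. Integrate $w_e\,a\cdot\gamma_e''$ over the parameter intervals on which $a\cdot\gamma_e<s$. An endpoint on the level $s$ contributes $w_e|a\cdot\gamma_e'|$, and an endpoint at a vertex contributes $-a\cdot f_{v,e}$. Summing gives (2.1).

Letting $s$ tend to $a\cdot v$ from above and from below, we get $\sum_{e\ni v}|a\cdot f_{v,e}|\le2\mathcal B$. We sum this over the coordinate directions. ∎

**Lemma 2.2 (Angles).** *Every loaded graph in $\mathbb R^m$ satisfies*
$$\sum_v\ \max_{e,e'\ni v}|f_{v,e}\wedge f_{v,e'}|\le m^2\mathcal B^2. \tag{2.2}$$

*Proof.* Projections onto coordinate planes do not increase the load, and $|f\wedge f'|$ is at most the sum of the corresponding quantities for these projections. It therefore suffices to prove the bound $\mathcal B^2/2$ when $m=2$.

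Replace each $\gamma_e$ by its piecewise affine interpolant on a fine uniform partition, and regard the nodes as vertices. As the mesh tends to zero, the forces at the original vertices converge, and the upper limit of the loads is at most $\mathcal B$. We may thus assume that every $\gamma_e$ is affine. We discard the constant edges, which exert no force.

Each edge is now a segment with tension $\theta=w_e|\gamma_e'|$. At each vertex with resultant $f\ne0$, attach a half-line in the direction $-f$ with tension $|f|$. All vertices are then balanced, and the tensions of the half-lines add up to $\mathcal B$.

Write $\tau$ for the unit tangents of the segments and half-lines. Balance means that the matrix-valued measure $\sum\theta\,\tau\otimes\tau\,\mathcal H^1$ is divergence free. Hence
$$\sum\theta\,\tau^\perp\otimes\tau^\perp\,\mathcal H^1=D^2\phi$$
for a convex function $\phi$ on $\mathbb R^2$ with finitely many affine pieces.

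Let $P$ be the convex hull of the values of $\nabla\phi$. Each vertex of $P$ is the value of $\nabla\phi$ on an unbounded piece. Along a large circle, the jumps of $\nabla\phi$ have total size at most $\mathcal B$. Thus $\operatorname{diam}P\le\mathcal B/2$, and the area of $P$ is at most $\mathcal B^2/4$.

A finite family of planar vectors with zero sum, laid end to end in angular order, bounds a convex polygon. If $f,f'$ belong to the family, this polygon contains a triangle with base $f$ and area at least $|f\wedge f'|/2$. Taking unions of families corresponds to taking Minkowski sums of polygons.

Let $P_v$ be the polygon of the forces at $v$. The subdifferential $\partial\phi(z)$ is, up to a rotation by $\pi/2$, the polygon of all the forces at the point $z$; here a segment passing through $z$ contributes two opposite forces. Area is superadditive under Minkowski sums, so
$$|\partial\phi(z)|\ge\sum_{v\text{ located at }z}|P_v|.$$
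Subdifferentials at distinct points have disjoint interiors and are contained in $P$. Therefore $\sum_v|P_v|\le\mathcal B^2/4$, which proves the claim. ∎

Estimate (2.2) controls the sum of the angles at the vertices. To turn such a bound into a count, we use a standard averaging argument. A set is **split** by a partition if it is not contained in a single element of the partition.

**Lemma 2.3.** *Given finitely many bounded sets $A_i\subset\mathbb R^m$ and $D>0$, there is a partition of $\mathbb R^m$ into half-open cubes of diameter less than $D$ which splits at most $2m^{3/2}D^{-1}\sum_i\operatorname{diam}A_i$ of them.*

*Proof.* Translate the grid of side $h=D/(2\sqrt m)$ by a vector chosen uniformly in $[0,h)^m$. The probability that $A_i$ is split is at most $m\operatorname{diam}(A_i)/h$. ∎

## 3. Almost parallel nets

### 3.1. Counting strings in a wedge

**Lemma 3.1.** *Let $T_1,\dots,T_p$ and $T'_1,\dots,T'_q$ be unit vectors in an inner product space, with $\sum T_i=\sum T'_i$.*

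*(i) If they all lie within distance $\theta$ of a unit vector, and $\max\{p,q\}\,\theta^2<2$, then $p=q$.*

*(ii) If $p=q$, then $\sum|T_i-X|^2=\sum|T'_i-X|^2$ for every unit vector $X$.*

*Proof.* For every unit vector $X$,
$$2(p-q)=\sum|T_i-X|^2-\sum|T_i'-X|^2.$$
This gives (ii). Under the assumption of (i) it gives $|p-q|<1$. ∎

### 3.2. Almost flat metrics

Let $d\ge2$. A smooth metric $g$ on the ball $B_{10}\subset\mathbb R^d$ is **almost flat** if its $C^2$ distance from the Euclidean metric is at most $\eta(d)$. We choose $\eta(d)>0$ so small that properties (a), (b) and (c) below hold in every orthonormal system of coordinates $(t,x)\in\mathbb R\times\mathbb R^{d-1}$. Norms without a subscript are Euclidean, and dots denote derivatives in $t$.

**(a)** We have $|u|/2\le|u|_g\le2|u|$ for all tangent vectors $u$. Geodesics parametrized by $g$-arclength satisfy $|\gamma''|\le1$.

In particular, along a geodesic graph $x=\xi(t)$ with $|\dot\xi|\le1$, the derivative $t'$ with respect to $g$-arclength lies in $[1/3,2]$.

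Geodesic graphs solve an equation $\ddot\xi=\Phi(t,\xi,\dot\xi)$. On the set $\mathcal R=\{|t|\le1,\ |x|\le5,\ |p|\le2\}$, the function $\Phi(t,x,p)$ tends to zero in $C^1$ as $\eta\to0$. Together with Gronwall's lemma, this gives the next property.

**(b)** Every geodesic graph in $B_1$ with slope at most one extends to a solution $\xi$ on $[-1,1]$, with $(t,\xi,\dot\xi)\in\mathcal R$. Call $\lambda=(\xi(0),\dot\xi(0))\in\mathbb R^{2d-2}$ its **label**. If $\xi,\xi_*$ are two such solutions and $y=\xi-\xi_*$, then on $[-1,1]$
$$|\ddot y|\le|y|+|\dot y|,\qquad c\,|\lambda-\lambda_*|\le|y|+|\dot y|\le C\,|\lambda-\lambda_*|. \tag{3.1}$$

Let $T(t,x,p)=(1,p)/|(1,p)|_g$, and set
$$\psi(t,x,p,q)=|T(t,x,p)-T(t,x,q)|_g^2.$$

**(c)** With $\xi,\xi_*,y$ as in (b),
$$c\,|\dot y|^2\le\psi(t,\xi,\dot\xi,\dot\xi_*)\le C\,|\dot y|^2,\qquad \Big|\frac{d}{dt}\psi(t,\xi,\dot\xi,\dot\xi_*)\Big|\le|y|^2+|\dot y|^2. \tag{3.2}$$

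To check (c), integrate $\partial_pT$ along the segment from $q$ to $p$. This writes $\psi=S[p-q,p-q]$, where $S=S(t,x,p,q)$ is a symmetric bilinear form. As $\eta\to0$, $S$ converges in $C^1$ to its Euclidean counterpart, which does not depend on $(t,x)$. The first part of (3.2) holds in the Euclidean case, and hence for small $\eta$. For the second part, we compute
$$\frac{d\psi}{dt}=\big(S_t+S_x\dot\xi+S_p\ddot\xi+S_q\ddot\xi_*\big)[\dot y,\dot y]+2S[\dot y,\ddot y].$$
The bracket tends to zero as $\eta\to0$, while $|\ddot y|\le o(1)(|y|+|\dot y|)$.

### 3.3. Cables

**Definition 3.2.** Let $g$ be almost flat and let $J\subset(-1,1)$ be an open interval. A **cable over $J$** is the part lying in the slab $\{t\in J\}$ of a geodesic net in $B_1$, provided that:

1. every edge meeting the slab is a graph over the $t$-axis with slope at most one;
2. every vertex in the slab is balanced, and the total multiplicities of the edges to its left and to its right are equal.

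We call $t$ the time. A time is **regular** if no vertex has that $t$-coordinate. By condition 2, the total multiplicity of the edges present at a regular time in $J$ is a constant $Q$, the **weight** of the cable.

**Example 3.3.** Two strings can cross arbitrarily often if they are allowed to bend slightly. Indeed, the graphs of $\pm j^{-3}\sin(jt)$ have curvature t a most $1/j$ and about $j/\pi$ crossings per unit length. Thus a bound on the load alone cannot control the number of branch points. Polygonal versions of these curves show that $k$ cannot be removed from the Theorem.

**Proposition 3.4.** *A cable of weight $Q\ge1$ has at most $(CdQ)^{4Q}$ branch points.*

*Proof.* Let $F(Q)$ be the supremum of the number of branch points of cables of weight at most $Q$, so that $F(0)=0$. It suffices to prove that
$$F(Q)+1\le C(dQ)^4\,\big(F(Q-1)+1\big). \tag{3.3}$$
Fix a cable of weight $Q$. For each edge $e$, let $\xi_e$ and $\lambda_e$ be its extension and its label.

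*Step one: the spread of the labels is almost conserved.* Let $W$ be the minimum, over regular times, of the diameter of the set of labels present at that time. Let $t_0$ attain the minimum, and let $\xi_*$, with label $\lambda_*$, be the extension of an edge present at $t_0$. At regular times define
$$\mathcal E(t)=\sum_{e\text{ present at }t}w_e\Big(\psi(t,\xi_e,\dot\xi_e,\dot\xi_*)+|\xi_e-\xi_*|^2\Big).$$

The function $\mathcal E$ does not jump at a vertex $(t,x)$. For the terms involving $\psi$, this is Lemma 3.1(ii) with $X=T(t,x,\dot\xi_*(t))$, each tangent being repeated according to its multiplicity. For the other terms, it follows from the equality of the multiplicities on the two sides.

By (3.2), $|\dot{\mathcal E}|\le C\mathcal E$ at regular times. By (3.1) and (3.2), $\mathcal E(t_0)\le CQW^2$. Hence $\mathcal E\le CQW^2$ on all of $J$, and every edge of the cable satisfies
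$$|\lambda_e-\lambda_*|\le R:=C\sqrt Q\,W. \tag{3.4}$$
If $W=0$, the cable lies on one geodesic and has no branch points. We now assume $W>0$.

*Step two: the angles are summable at the scale $W$.* Cut the edges at the ends of the slab, parametrize them by $g$-arclength, and apply the map
$$(t,x)\longmapsto\Big(t,\frac{x-\xi_*(t)}R\Big).$$
We obtain a loaded graph in $\mathbb R^d$. The vertices inside the slab remain balanced, because the differential of the map is linear.

With $y_e=\xi_e-\xi_*$, the velocity of the image of $e$ is $t'(1,\dot y_e/R)$, and its acceleration is
$$t''(1,\dot y_e/R)+(t')^2(0,\ddot y_e/R).$$
Both are bounded by $C$, thanks to (a), (3.1) and (3.4). The ends have total multiplicity $2Q$, and the cable has length at most $6Q$. Thus the load is at most $CQ$.

If two edges $e,e'$ meet at a vertex $v$ at time $t$, then $\xi_e(t)=\xi_{e'}(t)$. By (3.1), their forces in the new graph satisfy
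$$|f_{v,e}\wedge f_{v,e'}|\ge\frac{|\dot\xi_e(t)-\dot\xi_{e'}(t)|}{9R}\ge\frac{c\,|\lambda_e-\lambda_{e'}|}R.$$
Let $A_v$ be the set of labels of the edges at $v$. Lemma 2.2 gives
$$\sum_v\operatorname{diam}A_v\le Cd^2Q^2R\le Cd^2Q^{5/2}\,W, \tag{3.5}$$
where the sum runs over the vertices in the slab.

*Step three: the cable separates into lighter cables.* Apply Lemma 2.3 in $\mathbb R^{2d-2}$ with $D=W$. By (3.5), the resulting partition splits $A_v$ for at most $p\le Cd^{7/2}Q^{5/2}$ vertices. Their times cut $J$ into at most $p+1$ open intervals.

Let $J'$ be one of these intervals. At each vertex over $J'$, all labels lie in one cube. So, for each cube, the edges with labels in that cube form a cable over $J'$. Every branch point over $J'$ is a branch point of one of these cables, and their weights add up to $Q$.

At every regular time the labels have diameter at least $W$, while the cubes have diameter less than $W$. At least two of these cables are therefore nonempty, and each has weight at most $Q-1$.

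Finally, at most $Q$ vertices lie at each cutting time. The original cable thus has at most $(p+1)\,Q\,(F(Q-1)+1)$ branch points. This proves (3.3). ∎

## 4. The finiteness theorem

The upper bounds follow from one local statement.

**Theorem 4.1.** *Let $g$ be an almost flat metric on $B_{10}\subset\mathbb R^d$. Let $G\subset B_1$ be a geodesic net with $k$ unbalanced vertices, and let $\mathcal B$ be its load when the edges are parametrized by $g$-arclength. If $\Lambda=\mathcal B+2$, then $G$ has at most*
$$(k+1)\,(d\Lambda)^{C\Lambda}$$
*branch points.*

*Proof. Step one: we sort the edges by direction.* By Lemma 2.1 and (a), every vertex satisfies
$$\sum_{e\ni v}w_e\le4d\Lambda. \tag{4.1}$$
For $u\ne0$, set $\pi(u)=u\otimes u/|u|^2\in\mathbb R^{d^2}$. Then
$$|\pi(u)-\pi(u')|=\sqrt2\,\frac{|u\wedge u'|}{|u|\,|u'|}.$$
To each vertex and each edge we associate the sets
$$A_v=\{\pi(\tau_{v,e}):e\ni v\},\qquad A_e=\{\pi(\gamma_e'(r)):0\le r\le\ell_e\}.$$
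We have $\operatorname{diam}A_e\le C\int|\gamma_e''|$. Since $w_e\ge1$, Lemma 2.2 gives
$$\sum_v\operatorname{diam}A_v+\sum_e\operatorname{diam}A_e\le Cd^2\Lambda^2.$$

Apply Lemma 2.3 with $D=c_0\Lambda^{-1/2}$, where the universal constant $c_0\in(0,1)$ will be fixed in step two. Call a vertex **bad** if it is unbalanced, if $A_v$ is split, or if it is an endpoint of an edge $e$ for which $A_e$ is split. Call the other vertices **good**. The number $p$ of bad vertices satisfies
$$p\le k+Cd^5\Lambda^{5/2}. \tag{4.2}$$
For a cube $K$ of the partition, let $G_K$ be the net formed by the edges with $A_e\subset K$. All the edges at a good vertex belong to the same $G_K$.

*Step two: each $G_K$ is a union of cables.* Suppose that $G_K$ is nonempty. Choose a unit vector $a$ with $\pi(a)\in K$, and take $a$ as the direction of the $t$-axis. The edges of $G_K$ are then graphs with slope at most $D$.

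We apply (2.1) to the whole of $G$. Since $t'\ge1/3$ on the edges of $G_K$, their total multiplicity at any regular time is at most $3\Lambda$.

At a good vertex of $G_K$, the unit tangents oriented by increasing $t$ lie within $g$-distance $CD$ of $T(t,x,0)$. Counted with multiplicity, there are at most $3\Lambda$ of them on each side, and the sums on the two sides agree. Fix $c_0$ so small that $3\Lambda(CD)^2<2$. Lemma 3.1(i) shows that the multiplicities on the two sides are equal.

Let $p_K$ be the number of bad vertices of $G_K$. We have $p_K\ge1$, because a vertex maximizing $t$ on $G_K$ cannot be good. The times of these vertices cut $(-1,1)$ into at most $2p_K$ open intervals. Over each interval, $G_K$ is a cable of weight at most $3\Lambda$.

*Step three: we count.* At each cutting time there are at most $3\Lambda$ good vertices of $G_K$. By Proposition 3.4, the number of good branch points on $G_K$ is at most
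$$2p_K\big((Cd\Lambda)^{12\Lambda}+3\Lambda\big).$$
By (4.1), $\sum_Kp_K\le4d\Lambda\,p$. We sum over $K$, add the $p$ bad vertices, and use (4.2). ∎

*Proof of the first three statements of the Theorem.*

*Step one: nets in Euclidean space.* An extreme point of the convex hull of a net is a vertex, and it cannot be balanced. The net therefore lies in the affine span of its $k$ unbalanced vertices, and we may assume $2\le d\le k+2$. After a translation and a dilation it lies in $B_1$, and its load is $I$. Theorem 4.1 gives the stated bound. If the unbalanced vertices are $n$ leaves, then $k=I=n$.

*Step two: closed nets.* In this step and the next, constants depend on $(M,g)$, and we may assume $\dim M\ge2$. Rescaled normal coordinates provide $\rho>0$ and finitely many charts $\varphi:B_{10}\to M$ such that each $\rho^{-2}\varphi^*g$ is almost flat and the sets $\varphi(B_{1/2})$ cover $M$.

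Let $G$ be a closed net of length $L$, and read it in one chart. By the coarea inequality and Sard's theorem, there is $r\in(1/2,1)$ such that $\partial B_r$ avoids the vertices and meets the edges transversally, with total multiplicity at most $CL$. By (a), the net $G\cap\overline B_r$ has
$$k+\mathcal B\le CL.$$
We apply Theorem 4.1 and sum over the charts.

*Step three: discreteness of lengths.* Fix $L$, and let $\iota$ be half the injectivity radius. At a balanced vertex with two edges, the edges continue each other and have the same multiplicity. A closed net of length at most $L$ thus consists of closed geodesics and of geodesic arcs joining branch points.

The number of these pieces and their multiplicities are bounded in terms of $L$. For the arcs, this follows from step two and (4.1). For the closed geodesics, it follows from the lower bound $\iota$ on their lengths. After subdividing the pieces into a bounded number of edges shorter than $\iota$, only finitely many weighted graphs can occur.

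Fix one such graph, with vertex set $V$, and write $e^\pm$ for the endpoints of $e$. Define
$$\Omega=\{x\in M^V:\ 0<\operatorname{dist}(x_{e^-},x_{e^+})<\iota\ \text{ for all }e\},\qquad \mathcal L(x)=\sum_ew_e\operatorname{dist}(x_{e^-},x_{e^+}).$$
By (1.1), the length of a closed net with this graph is a critical value of the smooth function $\mathcal L$ on $\Omega$.

The squared distance is analytic in a neighborhood of the compact set $\{\operatorname{dist}\le\iota\}$. Hence $\mathcal L$ is globally subanalytic, and so is its set of critical values. A globally subanalytic subset of $\mathbb R$ is a finite union of points and intervals [DM]. By Sard's theorem, there are only finitely many critical values. ∎

**Corollary 4.2.** *For every $q\ge1$ there is a set $\mathcal D_q\subset\mathbb R$, with finitely many points in each bounded interval, which has the following property. If $V$ is a stationary integral $m$-varifold in an open subset of $\mathbb R^{m+q}$, with $m\ge2$, then its density belongs to $\mathcal D_q$ at all points of its support outside a set of Hausdorff dimension at most $m-3$. When $m=2$, the exceptional set is empty.*

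*Proof.* By Almgren's stratification theorem (see [W]), at every point outside such a set some tangent cone has the form $\mathbb R^{m-2}\times\mathbf C$, where $\mathbf C$ is a two-dimensional stationary integral cone in $\mathbb R^{q+2}$. The link of $\mathbf C$ is a stationary integral $1$-varifold in $\mathbb S^{q+1}$, and hence a closed geodesic net by [AA]. The density is the length of this net divided by $2\pi$. Since the round sphere is analytic, the discreteness of lengths applies. ∎

## 5. Exponential growth

We build nets that are symmetric about a horizontal axis, one layer at a time. Each new layer is much flatter than the previous ones. It is attached to them near every point where they cross the axis, and it crosses the axis once between any two consecutive such points.

We work in the closed upper half-plane. A **frame** is a finite graph whose edges are nondegenerate segments, which may cross each other. It has three kinds of vertices. **Pinned** vertices and **free** vertices lie in the open half-plane. **Feet** are distinct points of the axis, and each foot has exactly two edges, its **arms**, one rising to the left and one to the right. We require two conditions.

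**(F1)** The total length, as a function of the positions of the free vertices and the abscissae of the feet, has a critical point with positive definite Hessian at the given configuration.

**(F2)** Any two edges are non-parallel, or are disjoint, or leave a common vertex in different directions.

Condition (F2) is open, is invariant under affine maps, and prevents edges from overlapping.

**Theorem 5.1.** *For every $j\ge0$ there is a frame with $2^j-1$ feet in which the degrees of the pinned vertices add up to $10j$.*

*Proof.* For $j=0$ we take the empty frame. Given a frame with $N$ feet, we construct one with $2N+1$ feet, increasing the total degree of the pinned vertices by $10$.

*Step one: the new layer.* Let the feet $Z_1,\dots,Z_N$ have abscissae $t_1<\dots<t_N$. Complete these to an increasing sequence $t_0<\dots<t_{N+1}$, and set $\Delta_i=t_{i+1}-t_i$. Denote by $U$ the variables in (F1), by $U_0$ their given value, and by $\mathcal L(U)$ the length.

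Let $\sigma>0$ be small. We add the following vertices.

- For $i=0$ and $i=N+1$, pinned vertices $A_i=(t_i,\sigma^2a_i)$ and $B_i=(t_i,\sigma^2b_i)$, with $a_i=1$ and $b_i=2$.
- For $1\le i\le N$, a free vertex $A_i$ subdividing the right arm of $Z_i$, and a free vertex $B_i$ subdividing its left arm.
- For $0\le i\le N$, a new foot $Z_i'=(z_i,0)$, with $t_i<z_i<t_{i+1}$.

For $0\le i\le N$ we add the six edges
$$A_iA_{i+1},\quad B_iB_{i+1},\quad A_iB_{i+1},\quad B_iA_{i+1},\quad A_iZ_i',\quad Z_i'A_{i+1}. \tag{5.1}$$
The new graph has $2N+1$ feet, and the new pinned vertices have total degree $10$.

Let $R_i^+(U)$ and $R_i^-(U)$ be the vectors with vertical component one which point along the undivided right and left arms of $Z_i(U)$. For $1\le i\le N$, write
$$U=U_0+\sigma^2u,\qquad
\begin{aligned}
A_i&=Z_i(U)+\sigma^2a_iR_i^+(U)+\sigma^3y_i^+(1,0),\\
B_i&=Z_i(U)+\sigma^2b_iR_i^-(U)+\sigma^3y_i^-(1,0).
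\end{aligned} \tag{5.2}$$
For fixed $\sigma>0$, the variables $(u,a,b,y^\pm,z)$ are smooth local coordinates on the configurations of the new graph. We restrict to $a_i,b_i>0$.

*Step two: expansion of the length.* Below, $O(\sigma^5)$ denotes $\sigma^5$ times a function which is smooth in all the variables, including $\sigma$, up to $\sigma=0$. The length has three contributions.

First, the old edges before subdivision contribute
$$\mathcal L(U)=\mathcal L(U_0)+\frac{\sigma^4}2D^2\mathcal L(U_0)[u,u]+O(\sigma^5).$$

Second, subdividing an arm increases its length. Let $Y$ be the upper endpoint of the right arm of $Z_i$. Since $Y-Z_i$ is a positive multiple of $R_i^+(U)$, the terms of order $\sigma^2$ and $\sigma^3$ cancel, and
$$|A_i-Z_i|+|Y-A_i|-|Y-Z_i|=\sigma^4\,\frac{(y_i^+)^2}{2a_i|R_i^+(U_0)|^3}+O(\sigma^5).$$
The same formula holds for the left arm, with $b_i$, $y_i^-$ and $R_i^-$.

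Third, a new edge with horizontal extent $\ell>0$ and vertical extent $\sigma^2h$ has length $\ell+\sigma^4h^2/(2\ell)+O(\sigma^5)$. Every new vertex that is not pinned has equally many edges (5.1) on its left and on its right. The horizontal extents therefore add up to the constant $5(t_{N+1}-t_0)$.

It follows that the total length equals
$$\mathcal L(U_0)+5(t_{N+1}-t_0)+\sigma^4\mathcal G_\sigma,$$
where $\mathcal G_\sigma$ is smooth up to $\sigma=0$, and
$$\mathcal G_0=\frac12D^2\mathcal L(U_0)[u,u]+\sum_{i=1}^N\Big(\frac{(y_i^+)^2}{2a_i|R_i^+(U_0)|^3}+\frac{(y_i^-)^2}{2b_i|R_i^-(U_0)|^3}\Big)+\mathcal F(a,b,z). \tag{5.3}$$
Here
$$\begin{aligned}
\mathcal F=\sum_{i=0}^N\bigg[&\frac{(a_{i+1}-a_i)^2+(b_{i+1}-b_i)^2+(b_{i+1}-a_i)^2+(a_{i+1}-b_i)^2}{2\Delta_i}\\
&+\frac{a_i^2}{2(z_i-t_i)}+\frac{a_{i+1}^2}{2(t_{i+1}-z_i)}\bigg].
\end{aligned}$$

*Step three: the limit problem.* For positive $a$, the last two terms in the bracket have a nondegenerate minimum in $z_i$, at
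$$z_i=t_i+\Delta_i\,\frac{a_i}{a_i+a_{i+1}}\in(t_i,t_{i+1}).$$
The minimum value is $(a_i+a_{i+1})^2/(2\Delta_i)$. Eliminating $z$ leaves
$$\mathcal F^*(a,b)=\sum_{i=0}^N\frac{2a_i^2+2a_{i+1}^2+(b_{i+1}-b_i)^2+(b_{i+1}-a_i)^2+(a_{i+1}-b_i)^2}{2\Delta_i}.$$
This is a quadratic polynomial in $(a_i,b_i)_{1\le i\le N}\in\mathbb R^{2N}$ with positive definite Hessian. Its unique minimizer is nonnegative, because taking absolute values does not increase $\mathcal F^*$.

Write $\langle a\rangle_i$ for the average of $a_{i-1}$ and $a_{i+1}$ with weights proportional to $1/\Delta_{i-1}$ and $1/\Delta_i$, and similarly for $b$. The minimizer satisfies
$$3a_i=\langle b\rangle_i,\qquad 2b_i=\langle a\rangle_i+\langle b\rangle_i\qquad(1\le i\le N).$$
If $b_i=0$, then $b_{i-1}=0$, and by iteration $b_0=0$, which is false. Thus all $b_i$ are positive. The first equation then shows that all $a_i$ are positive, and the second gives $2b_i>3a_i$. In particular,
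$$0<a_i<b_i\qquad(0\le i\le N+1). \tag{5.4}$$

We have found a critical point of $\mathcal F$ in the admissible region. Its Hessian is positive definite, because the $z$-block is positive definite and its Schur complement is the Hessian of $\mathcal F^*$. Setting $u=0$ and $y^\pm=0$ in (5.3), we obtain a critical point of $\mathcal G_0$ with positive definite Hessian.

By the implicit function theorem, $\mathcal G_\sigma$ has a nearby critical point with positive definite Hessian for all small $\sigma>0$. This is (F1) for the new graph. For small $\sigma$, its feet are distinct, and each has one arm rising to the left and one to the right.

*Step four: verification of (F2).* The old edges, and the long pieces of the subdivided arms, converge to the edges of the old frame. Each short piece converges to a foot, and its direction converges to that of its arm. The two pieces of an arm leave their common vertex in almost opposite directions. Since the two arms of a foot are not parallel, (F2) for the old frame gives (F2) for all pairs of these edges when $\sigma$ is small.

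The edges (5.1) have height and slope $O(\sigma^2)$. Every other edge either stays at a fixed positive distance from the axis or has slope bounded away from zero. So (F2) holds for mixed pairs.

Finally, stretch the vertical coordinate by $\sigma^{-2}$. The edges (5.1) then converge to the corresponding segments between the points $(t_i,a_i)$, $(t_i,b_i)$ and $(z_i,0)$. By (5.4), two of these segments are disjoint or leave a common vertex in different directions, except for $A_iB_{i+1}$ and $B_iA_{i+1}$, which cross transversally. Since (F2) is open, it holds for small $\sigma$. ∎

*Proof of the last statement of the Theorem.* Take the union of the frame of Theorem 5.1 with its reflection in the axis. By (F1), the unit tangents add up to zero at each free vertex. At each foot, their horizontal components cancel by (F1), and their vertical components cancel by symmetry.

By (F2), distinct edges meet in finitely many points. We may therefore shorten each edge slightly at its pinned ends, so that the new endpoints lie on no other edge. This produces $20j$ leaves.

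Insert vertices at all the intersections of edges. Balance is preserved, because an edge passing through a point contributes two opposite unit vectors. The result is a geodesic net with multiplicity one whose only unbalanced vertices are the $20j$ leaves. Each of the $2^j-1$ feet is a branch point with four edges. ∎

## References

[AA] W. K. Allard and F. J. Almgren, *The structure of stationary one dimensional varifolds with positive density*, Invent. Math. 34 (1976).

[BFK] D. Burago, S. Ferleger and A. Kononenko, *Uniform estimates on the number of collisions in semi-dispersing billiards*, Ann. of Math. 147 (1998).

[BI] D. Burago and S. Ivanov, *Examples of exponentially many collisions in a hard ball system*, Ergodic Theory Dynam. Systems 41 (2021).

[DM] L. van den Dries and C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996).

[F] I. Frolov, *Geodesic nets on the Euclidean plane and closed surfaces*, preprint.

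[G] M. Gromov, *Singularities, expanders and topology of maps. Part 1: Homology versus volume in the spaces of cycles*, Geom. Funct. Anal. 19 (2009).

[GM] A. Gournay and Y. Memarian, *On critical nets in $\mathbb R^k$*, preprint.

[M] Y. Memarian, *On the maximum number of vertices of critically embedded graphs*, preprint.

[MSS] F. Maggi, A. Scardicchio and S. Stuvard, *Soap films with gravity and almost-minimal surfaces*, arXiv:1807.05200.

[NP] A. Nabutovsky and F. Parsch, *Geodesic nets: some examples and open problems*, Exp. Math. 32 (2023).

[S] D. Serre, *Hard spheres dynamics: weak vs strong collisions*, Arch. Ration. Mech. Anal. 240 (2021).

[V] L. N. Vaserstein, *On systems of particles with finite-range and/or repulsive interactions*, Comm. Math. Phys. 69 (1979).

[W] B. White, *Stratification of minimal surfaces, mean curvature flows, and harmonic maps*, J. Reine Angew. Math. 488 (1997).
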